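\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[Yang--Baxter dynamics and Gibbs measures]{Yang--Baxter dynamics and translation invariance of Gibbs measures in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Gibbs measure of the eight vertex model with positive weights is invariant under the even translations of the square lattice. This follows from a general theorem on Yang--Baxter integrable face models, which also covers the height models of Andrews, Baxter and Forrester. The proof is a Mermin--Wagner argument for an irreversible local Markov dynamics. The same dynamics identifies the sets of Gibbs measures at different values of the spectral parameter.
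\end{abstract}

\maketitle

\section{Introduction}

A basic problem about a lattice model is to find its Gibbs measures, that is, to describe what can be seen in the middle of a large domain with arbitrary boundary conditions. In three dimensions the boundary can hold an interface in place and thereby break translation invariance, see Dobrushin \cite{Dob}. In two dimensions interfaces are expected to fluctuate too much for this to happen.

The classical result of this kind is the theorem of Aizenman \cite{Aiz} and Higuchi \cite{Hig}, by which all Gibbs measures of the planar Ising model are translation invariant. It was extended to several other monotone systems by Georgii--Higuchi \cite{GH}, and to Potts and random cluster models by Coquille--Duminil-Copin--Ioffe--Velenik \cite{CDIV} and Glazman--Manolescu \cite{GM}. These proofs rest on the FKG inequality and on planar percolation. Without such tools one has results at very low temperature, see Dobrushin--Shlosman \cite{DS}.

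Exactly solvable models often lack the FKG property, and their exact solution concerns special boundary conditions. To our knowledge, it was not known whether all Gibbs measures are periodic for the two standard solvable generalizations of the Ising model: Baxter's eight vertex model \cite{Bax}, and the restricted height models of Andrews--Baxter--Forrester \cite{ABF}.

Another tool comes from random growth. Following Borodin--Ferrari \cite{BF} and Toninelli \cite{Ton}, Borodin--Bufetov \cite{BB} found an irreversible Markov chain that preserves the six vertex model on a torus. They suggested that a version of it on the whole plane could be used to study Gibbs measures. Nicoletti--Petrov \cite{NP} derived related chains from the Yang--Baxter equation by the methods of \cite{BP}, \cite{PS}. They constructed them on the plane for the KPZ states of the stochastic six vertex model. They also showed that in a quadrant, rates that grow with the number of the row make the spectral parameter change in time.

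In this work we use dynamics of this type to show that integrability forces translation invariance. We consider families of face models with finitely many spin values, either without constraints or with the height constraint of \cite{ABF}. We assume that the weights satisfy the Yang--Baxter equation, and that the transfer matrix becomes a shift at one end of the family. Our main result, Theorem \ref{th:main}, says that \emph{every Gibbs measure of every model in such a family is invariant under the translation by $(1,1)$}. No correlation inequality, symmetry of the weights, or condition on the temperature is assumed.

As a consequence, every Gibbs measure of the eight vertex model with arbitrary positive weights $a,b,c,d$ is invariant under $(1,1)$ and $(1,-1)$, see Theorem \ref{th:8v}. This is optimal, since the antiferroelectric phases break the odd translations. Theorem \ref{th:abf} is the corresponding statement for the models of \cite{ABF}. Along the way we prove that the dynamics preserves each individual Gibbs measure on the plane (Theorem \ref{th:mw}). We also prove that the simplex of Gibbs measures, together with the action of translations and the laws of the rows, does not depend on the spectral parameter (Theorem \ref{th:flow}). This is a form of Baxter's $Z$-invariance \cite{BaxZ} that is valid for all boundary conditions.

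The reason behind the result is that in an integrable model the diagonal translation belongs to a continuous family of symmetries, and continuous symmetries are not broken in the plane. The latter principle is due to Mermin--Wagner \cite{MW}; for translations of particle systems in the continuum see \cite{FP}, \cite{Ric}. The Yang--Baxter equation was used to produce a different symmetry, rotation invariance of critical random cluster models, in \cite{DKKMO}.

Two questions remain outside of this paper. We do not count the periodic phases. We also do not cover the six vertex model itself, for which the jumps of the dynamics have unbounded length. There an additional hypothesis is necessary: any set of filled horizontal lines, with no vertical arrows, is frozen and so defines a Gibbs measure.

The proofs below are self-contained, apart from the Yang--Baxter equation of \cite{ABF}, the standard construction of particle systems \cite{Lig}, and a uniqueness theorem from \cite{CFMT} that is needed for exceptional eight vertex weights. The Appendix explains the argument in terms of transfer matrices.

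\section{Preliminaries}

We write $z=(x,y)$ for vertices of $\Z^2$ and $e_1,e_2$ for the unit vectors. Let $|z|=\max(|x|,|y|)$, $\Lambda_n=\{|z|\le n\}$, and let $\dist$ be the graph distance. Spins take values in $S=\{1,\dots,r\}$, $r\ge2$. We treat two cases together. In the \emph{free case} any two elements of $S$, equal or not, are called adjacent. In the \emph{restricted case} $m$ and $m'$ are adjacent if $|m-m'|=1$. An assignment of spins is \emph{admissible} if it has adjacent values at the ends of each edge. A \emph{state} is an admissible assignment $h$ on $\Z^2$.

A face with spins $p,p'$ on its bottom side and $q,q'$ on its top side, both read from left to right, has weight $W(p,p';q,q')$. We assume that it is positive if the face is admissible, and zero otherwise. Let $W_z(h)$ be the weight of the face whose lower left corner is $z$.

For a finite $V\subset\Z^2$, let $\gamma_Vg(h)$ be the average of $g$ over the states that equal $h$ outside $V$, weighted by the product of the weights of all faces that touch $V$. We write $\gamma_z$ for $\gamma_{\{z\}}$. A probability measure $\mu$ on states is a \emph{Gibbs measure} if $\mu(\gamma_Vg)=\mu(g)$ for all finite $V$ and all \emph{local} $g$, that is, functions of finitely many spins. The set of Gibbs measures, with the weak topology, is denoted by $\G(W)$.

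Let $W^u$ be a family of weights that is continuously differentiable in $u$, where $u$ runs over an open interval. A dot denotes $\partial_u$. Let $N(p,q)$ be the set of spins adjacent to both $p$ and $q$. For adjacent $p,p'$ and adjacent $q,q'$, define matrices with rows $m\in N(p,q)$ and columns $m'\in N(p',q')$ by
\begin{align*}
M(m,m')&=W(p,p';m,m')\,W(m,m';q,q'),\\
D(m,m')&=\dot W(p,p';m,m')\,W(m,m';q,q')-W(p,p';m,m')\,\dot W(m,m';q,q').
\end{align*}
We call the family \emph{integrable} if there are real square matrices $X_{pq}$, indexed by $N(p,q)$ and continuous in $u$, such that for all such $p,p',q,q'$
\begin{equation}\label{eq:S}
D=X_{pq}M-MX_{p'q'}.
\end{equation}
This is Sutherland's relation \cite{Sut}, the differential form of the Yang--Baxter equation. Indeed, let $M^{u,v}$ be defined as $M$, with $W^u$ in the first factor and $W^v$ in the second. The Yang--Baxter equation reads
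\begin{equation}\label{eq:YB}
R_{pq}(u,v)\,M^{u,v}=M^{v,u}\,R_{p'q'}(u,v).
\end{equation}
If $R$ is smooth and $R(u,u)=1$, then differentiation in $v$ at $v=u$ gives \eqref{eq:S} with $X=\partial_vR$.

Multiplication of $W^u$ by a smooth positive function of $u$ affects neither \eqref{eq:S} nor $\G(W^u)$. We call the family \emph{regular} if, after such a multiplication,
\begin{equation}\label{eq:reg}
W^u(p,p';q,q')\to\mathbf 1_{p=q'}\qquad\text{for all admissible faces}
\end{equation}
as $u$ tends to one of the ends of the interval.

A \emph{cut} is a sequence of vertices $\Gamma=(z_k)_{k\in\Z}$ such that $z_k$ lies on the diagonal $x-y=k$ and $z_{k+1}-z_k\in\{e_1,-e_2\}$. Every row is a cut. Let $\Gamma^+$ be the set of vertices $z_k+(j,j)$ with $j\ge1$, and put $\Gamma_I=\{z_k:k\in I\}$. A \emph{path} is a sequence of spins $(\sigma_k)$ in which consecutive terms are adjacent.

\begin{lemma}\label{lem:comb}
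(a) Two states that agree outside a finite set $V$ are joined by a chain of states in which each step changes one spin in $V$.

(b) Let $h$ be admissible on $\Gamma\cup\Gamma^+$, and let $\sigma$ be a path that agrees with $h|_\Gamma$ outside a finite interval $I$. Then there is an admissible assignment on $\Gamma\cup\Gamma^+$ that equals $\sigma$ on $\Gamma$ and equals $h$ at distance at least $r$ from $\Gamma_I$.
\end{lemma}

\begin{proof}
Only the restricted case needs a proof.

(a) The difference of the two states $h,h'$ is even. Suppose that $h>h'$ somewhere, and among such vertices choose $z$ with the largest $h_z$. A neighbor $v$ with $h_v=h_z+1$ would satisfy $h'_v\le h'_z+1<h_v$, so there is none. Hence $h_z$ can be lowered by $2$. This step, or the same step for $h'$, decreases $\sum|h-h'|$.

(b) Take the median of $h_z$, $\max_{k\in I}(\sigma_k-\dist(z,z_k))$ and $\min_{k\in I}(\sigma_k+\dist(z,z_k))$. The three functions have the same parity and change by $\pm1$ along edges, hence so does the median. It takes values in $S$ and equals $h$ at distance at least $r$ from $\Gamma_I$. It equals $\sigma$ on $\Gamma$ because $\dist(z_j,z_k)=|j-k|$.
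\end{proof}

By part (a), a measure that is invariant under all $\gamma_z$ is a Gibbs measure.

From now on $W^u$ is an integrable family. Constants denoted by $C$ may change from line to line. They are uniform for $u$ in a compact interval.

\section{Description of the dynamics}

Fix $u$. For a state $h$, let $X_z$, $M_z$, $D_z$ be the matrices $X_{pq}$, $M$, $D$ for
$$
p=h_{z-e_2},\qquad q=h_{z+e_2},\qquad p'=h_{z+e_1-e_2},\qquad q'=h_{z+e_1+e_2}.
$$
They do not depend on the row that contains $z$. Put $E_z=\partial_u\log W_z$. At the entry $(h_z,h_{z+e_1})$ we have $M_z=W_{z-e_2}W_z$ and $D_z/M_z=E_{z-e_2}-E_z$.

A \emph{jump starting at $z$} is specified by a spin $n\ne h_z$ that is adjacent to $h_{z-e_2}$, $h_{z+e_2}$ and $h_{z-e_1}$. In the free case the jump replaces $h_z$ by $n$. In the restricted case $n=h_z\pm2$. If $n=h_z+2$, we take the longest segment $z,z+e_1,\dots,z+ie_1$, $i\ge0$, along which $h$ decreases, and we raise all its spins by $2$. By induction along the segment, $h_{v\pm e_2}=h_v+1$ at each of its vertices $v$, so the result is a state. If $n=h_z-2$, we lower the longest increasing segment instead. In all cases the jump takes place inside
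$$
\Sigma_z=\{z,z+e_1,\dots,z+(r-1)e_1\}.
$$
If $h'$ is the result of the jump, we set
\begin{equation}\label{eq:rate}
c_z(h,h')=X_z(n,h_z)\,\frac{M_{z-e_1}(h_{z-e_1},n)}{M_{z-e_1}(h_{z-e_1},h_z)},
\end{equation}
and we set $c_z(h,h')=0$ for all other $h'$. These rates may be negative. The reversed rates are $\tilde c_z(h,h')=c_z(h',h)\,w(h')/w(h)$, where $w$ is the product of the weights of the faces that touch $\Sigma_z$. Define
$$
L_zg(h)=\sum_{h'}c_z(h,h')\bigl(g(h')-g(h)\bigr),\qquad
\kappa_z(h)=\sum_{h'}\bigl(\tilde c_z(h,h')-c_z(h,h')\bigr),
$$
and define $\tilde L_z$ as $L_z$, with $\tilde c_z$ in place of $c_z$. The adjoint of $L_z$ with respect to $w$ is $\tilde L_z+\kappa_z$. In particular,
\begin{equation}\label{eq:parts}
\gamma_{\Sigma_z}\kappa_z=0,\qquad\mu(L_zg)=\mu(\kappa_zg)\quad\text{for }\mu\in\G(W^u)\text{ and local }g.
\end{equation}

The next lemma is the only place where integrability enters the general theory.

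\begin{lemma}\label{lem:div}
There is a local function $J_0$, continuous in $u$, whose translates $J_z$ satisfy
\begin{equation}\label{eq:div}
\kappa_z=E_{z-e_2}-E_z+J_{z+e_1}-J_z.
\end{equation}
\end{lemma}

\begin{proof}
Consider a jump from $h'$ to $h$ that changes the spins at $z,\dots,z'=z+ie_1$. We claim that
\begin{equation}\label{eq:rev}
\tilde c_z(h,h')=X_{z'}(h_{z'},h'_{z'})\,\frac{M_{z'}(h'_{z'},h_{z'+e_1})}{M_{z'}(h_{z'},h_{z'+e_1})}.
\end{equation}
For $v$ in this segment put
$$
\varphi_v=\prod_{v'<v}M_{v'}(h_{v'},h_{v'+e_1})\cdot X_v(h_v,h'_v)\cdot\prod_{v'\ge v}M_{v'}(h'_{v'},h'_{v'+e_1}),
$$
where $v'$ runs over $\{z-e_1\}\cup\Sigma_z$, ordered from left to right. Then $\varphi_z=c_z(h',h)w(h')$, and $\varphi_{z'}/w(h)$ is the right-hand side of \eqref{eq:rev}. If $z\le v<z'$, then we are in the restricted case, and $h_v$ and $h'_{v+e_1}$ differ by $3$. The corresponding entries of $M_v$ and $D_v$ vanish, so this entry of \eqref{eq:S} reads
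$$
X_v(h_v,h'_v)\,M_v(h'_v,h'_{v+e_1})=M_v(h_v,h_{v+e_1})\,X_{v+e_1}(h_{v+e_1},h'_{v+e_1}).
$$
Thus $\varphi_v=\varphi_{v+e_1}$, and \eqref{eq:rev} follows.

Conversely, let $m\ne h_{z'}$ be adjacent to $h_{z'\pm e_2}$ and $h_{z'+e_1}$. Then exactly one jump into $h$ ends at $z'$ and has $h'_{z'}=m$. In the restricted case it occupies the longest segment that ends at $z'$ and along which $h$ decreases (if $m<h_{z'}$) or increases (if $m>h_{z'}$).

Let $\alpha_{z,i}(h)$ be the sum of $\tilde c_z(h,h')$ over the jumps into $h$ that occupy $z,\dots,z+ie_1$. Put
$$
j_z=\frac{(M_{z-e_1}X_z)(h_{z-e_1},h_z)}{M_{z-e_1}(h_{z-e_1},h_z)}.
$$
By \eqref{eq:rate} we have $\sum_{h'}c_z(h,h')=j_z-X_z(h_z,h_z)$. By \eqref{eq:rev} and \eqref{eq:S},
$$
X_z(h_z,h_z)+\sum_{i=0}^{r-1}\alpha_{z-ie_1,i}=\frac{(X_zM_z)(h_z,h_{z+e_1})}{M_z(h_z,h_{z+e_1})}=E_{z-e_2}-E_z+j_{z+e_1}.
$$
Therefore $\kappa_z=E_{z-e_2}-E_z+j_{z+e_1}-j_z+\sum_i(\alpha_{z,i}-\alpha_{z-ie_1,i})$. This is \eqref{eq:div} with $J_z=j_z+\sum_i\sum_{l=1}^i\alpha_{z-le_1,i}$.
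\end{proof}

We fix $\rho\ge r$ such that $c_z$, $\tilde c_z$, $\kappa_z$ and $J_z$ depend only on the spins in $z+\Lambda_\rho$. They involve only the row of $z$ and the two neighboring rows.

The rates \eqref{eq:rate} are bounded, and $\gamma_{\Sigma_z}$ gives each jump a probability that is bounded below. Hence for a large constant $C_0$ both operators $\pm L_z+C_0(\gamma_{\Sigma_z}-1)$ have nonnegative jump rates. Our dynamics $\mathcal D$ is the Markov process with generator
$$
\sum_z\bigl(L_z+C_0(\gamma_{\Sigma_z}-1)\bigr).
$$
Its rates are bounded and have finite range, so it is well defined on the whole plane, and local functions form a core \cite[Chapter I]{Lig}. We write $L=\sum_zL_z$. On a local function this is a finite sum.

\begin{remark}
The six vertex model with weights $a,b,c$ corresponds to the restricted case with $S=\Z$. There the fraction in \eqref{eq:rate} takes the values $a/b$, $b/a$, $ab/c^2$ and $c^2/ab$. One obtains the jumps and the rates of \cite{BB}, with the two axes exchanged.
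\end{remark}

\section{Invariance of the Gibbs measures under the dynamics}

On a torus the sum of \eqref{eq:div} over all $z$ vanishes, and so the Gibbs measure is stationary. On the plane the dynamics could in principle move one Gibbs measure to another. We now show that it does not. This is the step that uses the recurrence of $\Z^2$.

\begin{theorem}\label{th:mw}
We have $\mu(Lg)=0$ for every $\mu\in\G(W^u)$ and every local $g$. Consequently, $\mathcal D$ preserves every Gibbs measure.
\end{theorem}

\begin{proof}
Consider the bounded symmetric kernel $P(z,z')=\mu(\kappa_z\kappa_{z'})$. By \eqref{eq:parts} it equals $\mu(L_z\kappa_{z'})$, so it vanishes for $|z-z'|>2\rho$. By \eqref{eq:div}, the sum $\sum_{z'\in\Lambda_n}\kappa_{z'}$ depends only on spins near the boundary of $\Lambda_n$. For large $n$ it is therefore annihilated by $L_z$, which shows that $\sum_{z'}P(z,z')=0$. Hence for any finitely supported $f:\Z^2\to\mathbb R$,
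\begin{align*}
\mu\Bigl(\bigl(\textstyle\sum_zf(z)\kappa_z\bigr)^2\Bigr)&=-\frac12\sum_{z,z'}P(z,z')\bigl(f(z)-f(z')\bigr)^2\\
&\le C\sum_{|z-z'|\le2\rho}\bigl(f(z)-f(z')\bigr)^2.
\end{align*}
Let $f=1$ on $\Lambda_n$, $f(z)=2-\log|z|/\log n$ for $n\le|z|\le n^2$, and $f=0$ elsewhere. Then the right-hand side is at most $C/\log n$. For large $n$ we have $Lg=\sum_zf(z)L_zg$, so \eqref{eq:parts} and the Cauchy--Schwarz inequality give
$$
|\mu(Lg)|=\Bigl|\mu\Bigl(g\sum_zf(z)\kappa_z\Bigr)\Bigr|\le\frac{C\|g\|_\infty}{\sqrt{\log n}}.
$$
It remains to let $n\to\infty$.
\end{proof}

\section{Change of the spectral parameter}

We now multiply the rates in the row $y$ by $y$, as in \cite{PS}, \cite{NP}. Put
$$
B=\sum_{z=(x,y)}y\,L_z,
$$
and recall that $L_z$ depends on $u$. A \emph{trajectory} is a family $\mu_u\in\G(W^u)$ such that
\begin{equation}\label{eq:traj}
\frac{d}{du}\,\mu_u(g)=\mu_u(Bg)\qquad\text{for all local }g.
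\end{equation}

To construct trajectories we fix a compact interval of parameters, a point $u_0$ in it, and a sign $\eps=\pm1$. We let $u=u_0+\eps t$ vary in this interval, with $t\ge0$. The operators
$$
\A_z=\eps yL_z+C_0|y|(\gamma_{\Sigma_z}-1),\qquad\A^n=\sum_{z\in\Lambda_n}\A_z,\qquad\A=\sum_z\A_z
$$
depend on $t$ and have nonnegative jump rates. For a family of Gibbs measures, \eqref{eq:traj} is equivalent to $\frac d{dt}\mu_u(g)=\mu_u(\A g)$. Let $\tilde\A^n$ be defined as $\A^n$, with $\tilde L_z$ in place of $L_z$. Put $\rho'=2\rho+1$.

\begin{lemma}\label{lem:comm}
Let $Q$ be one of the operators $[\A^n,\gamma_z]$, $[\tilde\A^n,\gamma_z]$, $\partial_t\gamma_z$. Then
$$
\|Qf\|\le Cn\sum_{|z'-z|\le\rho'}\|f-\gamma_{z'}f\|.
$$
Here $\|\cdot\|$ is either the uniform norm, or the $L^1$ norm with respect to the weights of the states in a box that contains $z+\Lambda_{\rho'}$, the spins outside the box being fixed.
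\end{lemma}

\begin{proof}
The summands of $\A^n$ and $\tilde\A^n$ with index outside $z+\Lambda_{\rho+1}$ commute with $\gamma_z$. Also, $Q$ annihilates constants. Hence $Qf(h)=\sum_{h'}q(h,h')(f(h')-f(h))$, where $|q|\le Cn$ and $h'=h$ outside $z+\Lambda_{\rho'}$. By Lemma \ref{lem:comb}(a), $f(h')-f(h)$ is a sum of a bounded number of increments of $f$ under a change of one spin $z'\in z+\Lambda_{\rho'}$. Such an increment is also an increment of $f-\gamma_{z'}f$. The weights of all states involved differ by bounded factors, so the bound holds in both norms.
\end{proof}

We will use the lemma together with the following iteration. Suppose that functions $0\le m_z(t)\le\bar m$ satisfy
\begin{equation}\label{eq:gron}
m_z(t)\le Cn\int_0^t\sum_{|z'-z|\le\rho'}m_{z'}(s)\,ds\qquad\text{whenever }|z-z_0|\le n/2.
\end{equation}
Substituting this inequality into itself $j=\lfloor n/2\rho'\rfloor$ times, we get $m_{z_0}(t)\le\bar m\,(Cnt)^j/j!$. So there is $t_0>0$, which depends only on $C$ and $\rho'$, such that
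\begin{equation}\label{eq:small}
m_{z_0}(t)\le\bar m\,2^{-\lfloor n/2\rho'\rfloor}\qquad\text{for }t\le t_0.
\end{equation}

\begin{theorem}\label{th:flow}
Every $\mu\in\G(W^u)$ lies on exactly one trajectory defined for all values of the parameter. The resulting maps $\G(W^u)\to\G(W^v)$ are affine homeomorphisms. They commute with all translations of $\Z^2$ and preserve the law of every row.
\end{theorem}

\begin{proof}
Since $t_0$ is uniform on compact intervals, it suffices to prove existence and uniqueness for $t\le t_0$, for both signs $\eps$.

\emph{Existence.} Let $\nu^n_t$ be the law at time $t$ of the chain with generator $\A^n$ started from $\mu\in\G(W^{u_0})$. The spins outside $\Lambda_{n+\rho}$ never move. Condition on them, and write the conditional law as $f_tw_t$, where $w_t$ is the product of the weights $W^u$ of the faces that touch $\Lambda_{n+\rho}$. Then $f_0$ is constant, and the forward equation is
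\begin{equation}\label{eq:fwd}
\partial_tf_t=(\tilde\A^n+Y)f_t,\qquad Y=\eps\sum_{z\in\Lambda_n}y\kappa_z-\partial_t\log w_t.
\end{equation}
Apply \eqref{eq:div} and sum by parts. Away from the boundary of $\Lambda_n$ the terms $J_z$ cancel in $\sum y\kappa_z$, and each $E_z$ gets the coefficient $(y+1)-y=1$. These $E_z$ cancel against $\partial_t\log w_t$. Thus $Y$ does not depend on the spins in $\Lambda_{n-\rho-1}$, and it commutes with $\gamma_z$ for $z$ in this box. For such $z$ the function $\phi_t=f_t-\gamma_zf_t$ satisfies
$$
\partial_t\phi_t=(\tilde\A^n+Y)\phi_t+\bigl([\tilde\A^n,\gamma_z]-\partial_t\gamma_z\bigr)f_t,\qquad\phi_0=0.
$$
The evolution \eqref{eq:fwd} does not increase the $L^1(w_t)$ norm, because it is the evolution of a signed measure under a Markov chain. Fix $z_0$ and let $n$ be large. By Duhamel's formula and Lemma \ref{lem:comm}, the functions $m_z(t)=\|f_t-\gamma_zf_t\|_{L^1(w_t)}\le2$ satisfy \eqref{eq:gron}. Averaging \eqref{eq:small} over the fixed spins, we find that $\nu^n_t-\nu^n_t\gamma_{z_0}\to0$ in total variation.

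For local $g$ and large $n$ we have $\frac d{dt}\nu^n_t(g)=\nu^n_t(\A g)$, and this is bounded uniformly in $n$. Hence along a subsequence $\nu^n_t$ converges for all $t\le t_0$, and the limit satisfies the same equation. The limit is invariant under every $\gamma_{z_0}$, so it is a Gibbs measure for $W^{u_0+\eps t}$. We have obtained a trajectory.

\emph{Uniqueness.} Let $\mu_u$ be any trajectory, $g$ a local function, and $t\le t_0$. For large $n$, let $g_s$ solve the backward equation $\partial_sg_s=-\A^ng_s$ with $g_t=g$. It depends only on the spins in $\Lambda_{n+\rho}$, and
\begin{equation}\label{eq:dual}
\mu_{u_0+\eps t}(g)-\mu_{u_0}(g_0)=\int_0^t\sum_{z\notin\Lambda_n}\mu_{u_0+\eps s}(\A_zg_s)\,ds.
\end{equation}
The function $g_s-\gamma_zg_s$ solves the backward equation with the source $-([\A^n,\gamma_z]+\partial_s\gamma_z)g_s$. It vanishes at $s=t$ unless $g$ depends on $h_z$. The backward evolution does not increase the uniform norm. Therefore the functions $m_z(t-s)=\|g_s-\gamma_zg_s\|_\infty\le2\|g\|_\infty$ satisfy \eqref{eq:gron} for every $z_0$ with $|z_0|\ge n-\rho$.

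The sum in \eqref{eq:dual} has $O(n)$ nonzero terms. By Lemma \ref{lem:comb}(a) and \eqref{eq:small}, each is at most $Cn\|g\|_\infty2^{-\lfloor n/2\rho'\rfloor}$. Hence $\mu_{u_0+\eps t}(g)=\lim_n\mu_{u_0}(g_0)$, uniformly over all trajectories. This shows that $\mu_{u_0+\eps t}$ is determined by $\mu_{u_0}$, and that it is a continuous affine function of it. By uniqueness, the maps from $u$ to $v$ and from $v$ to $u$ are inverse to each other.

\emph{Translations and rows.} A translation changes $B$ by a multiple of $L$. By Theorem \ref{th:mw} this does not affect \eqref{eq:traj}, so a translate of a trajectory is a trajectory. If $g$ depends only on the row $y$, then $Bg=yLg$, and $\mu_u(g)$ is constant by the same theorem.
\end{proof}

\section{Translation invariance}

For a regular family it is natural to follow a trajectory to the end \eqref{eq:reg}, where each row is a shifted copy of the previous one. However, we have not shown that the law of a row determines a Gibbs measure. So we first introduce a larger conserved quantity, which also records off-diagonal matrix elements.

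Let $I=[l,b]$ be an interval in $\Z$. A real matrix $A(\sigma,\eta)$ indexed by paths is \emph{supported in $I$} if it vanishes unless $\sigma_k=\eta_k$ for all $k\le l$ and all $k\ge b$, and in that case depends only on $\sigma|_I$ and $\eta|_I$. These \emph{local matrices} form an algebra with the norm $\|A\|=\max_\sigma\sum_\eta|A(\sigma,\eta)|$. For two paths $\xi,\zeta$ on $I$ with the same end values, let $e_{\xi\zeta}$ be the matrix supported in $I$ whose only nonzero entry on $I$ is $1$, at $(\xi,\zeta)$. A matrix $A$ supported in $I$ is a combination of at most $r^{2|I|}$ of these, with coefficients bounded by $\|A\|$.

Let $\Gamma$ be a cut. We call a finite set $V\subset\Gamma^+$ \emph{large} if it contains all vertices of $\Gamma^+$ at distance at most $r$ from $\Gamma_I$. Then every face above $\Gamma$ that touches $\Gamma_I$ also touches $V$. Let $h$ be a state, $\sigma=h|_\Gamma$, and let $\eta$ be a path that agrees with $\sigma$ outside $I$. For a local function $\phi$ of the spins in $\Gamma\cup\Gamma^+$, put
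$$
\psi_V(\eta;\phi)=\sum_{h'}\phi(h')\prod_{\text{faces touching }V}W(h'),\qquad\psi_V(\eta)=\psi_V(\eta;1).
$$
The sum is over the admissible assignments $h'$ on $\Gamma\cup\Gamma^+$ that equal $\eta$ on $\Gamma$ and $h$ on $\Gamma^+\setminus V$. For large sets $V\subset V'$ we have
\begin{equation}\label{eq:cons}
\gamma_{V'}\,\frac{\psi_V(\eta;\phi)}{\psi_V(\sigma)}=\frac{\psi_{V'}(\eta;\phi)}{\psi_{V'}(\sigma)}.
\end{equation}
Indeed, summation over the spins in $V$ cancels the denominator on the left. What remains is a sum over the spins in $V'\setminus V$ that are compatible with $\sigma$. By Lemma \ref{lem:comb}(b), these are the same as the ones compatible with $\eta$.

Let $\mu$ be a Gibbs measure, and let $F$ be a local function that does not depend on the spins in $\Gamma^+$. Define
$$
\langle F;A\rangle_\Gamma=\mu\Bigl(F\,\frac{(A\psi_V)(\sigma)}{\psi_V(\sigma)}\Bigr),\qquad(A\psi_V)(\sigma)=\sum_\eta A(\sigma,\eta)\psi_V(\eta).
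$$
By \eqref{eq:cons} this does not depend on the large set $V$. When $\Gamma$ is the row $y$, we write $\langle F;A\rangle_y$, and we put
$$
\omega_y(A)=\langle1;A\rangle_y.
$$
The vertices of a row are numbered by $k=x-y$. Therefore the translation of $\mu$ by $(1,1)$ replaces $\omega_y$ by $\omega_{y-1}$.

\begin{lemma}\label{lem:omega}
Each $\omega_y(A)$ is constant along trajectories. There is $K_0\ge1$ such that $0\le\omega_y(e_{\xi\zeta})\le K_0^{|I|}$ for all $u$, all $\mu\in\G(W^u)$, and all $y,I,\xi,\zeta$.
\end{lemma}

\begin{proof}
Translates of trajectories are trajectories, so we may take $y=0$. Let $\chi$ be the indicator of $\sigma|_I=\xi$, and on this event let $\eta$ be obtained from $\sigma$ by replacing $\xi$ with $\zeta$. Then $\omega_0(e_{\xi\zeta})=\mu_u(g)$, where $g=\chi\,\psi_V(\eta)/\psi_V(\sigma)$.

The function $g$ depends only on the rows $y\ge0$. So for large $n$, by \eqref{eq:parts},
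$$
\mu_u(Bg)=\mu_u(Hg),\qquad H=\sum_{z\in\Lambda_n,\ y\ge1}y\,\kappa_z.
$$
The function $H$ also depends only on the rows $y\ge0$. By \eqref{eq:div} and summation by parts, $H=H_1+H_2$, where $H_1$ is the sum of $E_z$ over the faces that touch $V$, and $H_2$ does not depend on the spins in $V\cup\Gamma_I$. Since $g$ does not depend on the spins in $V$, and $\partial_u\psi_V(\cdot)=\psi_V(\cdot\,;H_1)$, we have
$$
\gamma_V(Hg)=g\,\frac{\psi_V(\sigma;H_1)}{\psi_V(\sigma)}+gH_2,\qquad
\dot g=\chi\,\frac{\psi_V(\eta;H_1)}{\psi_V(\sigma)}-g\,\frac{\psi_V(\sigma;H_1)}{\psi_V(\sigma)}.
$$
Adding these identities, we obtain
$$
\frac d{du}\,\omega_0(e_{\xi\zeta})=\mu_u(Hg+\dot g)=\mu_u\Bigl(\chi\,\frac{\psi_V(\eta;H)}{\psi_V(\sigma)}\Bigr).
$$
By \eqref{eq:cons} we can replace $V$ here by a set $V'$ that contains $\Sigma_z$ for all $z$ that occur in $H$. Then $\psi_{V'}(\eta;\kappa_z)=0$, because $\gamma_{\Sigma_z}\kappa_z=0$. Thus the derivative vanishes.

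By the first claim and Theorem \ref{th:flow}, it is enough to check the bound at one fixed value of $u$. There $\psi_V(\eta)/\psi_V(\sigma)\le C^{|V|}$, and we can choose $V$ with $|V|\le C|I|$.
\end{proof}

Put $K=r^2K_0$. Then $|\omega_y(A)|\le K^{|I|}\|A\|$ for $A$ supported in $I$. The point is that $K$ stays fixed when the weights degenerate.

Assume now that the family is regular. Let $U_k$ be the matrix supported in $[k-1,k+1]$ with entries
$$
U_k(\sigma,\eta)=W(\sigma_k,\sigma_{k+1};\sigma_{k-1},\eta_k).
$$
By \eqref{eq:reg}, $\|U_k-1\|\to0$ at the regular end of the interval. Near this end $U_k$ is invertible, its inverse has the same support, and
$$
\|U_kAU_k^{-1}-A\|\le\delta\|A\|\quad\text{for all local }A,\qquad\text{where }0<\delta=\delta(u)\to0.
$$
Note that $U_k$ commutes with every matrix supported in an interval that does not contain $k$. For $A$ supported in $[l,b]$, define $A_n=A$ for $n>b$ and $A_n=U_nA_{n+1}U_n^{-1}$ for $n\le b$.

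\begin{lemma}\label{lem:step}
Suppose that $K\delta\le1/2$, and let $\mu\in\G(W^u)$. If a local function $F$ depends only on the rows with numbers at most $y$, then
\begin{equation}\label{eq:step}
\langle F;A\rangle_{y+1}=\lim_{n\to-\infty}\langle F;A_n\rangle_y.
\end{equation}
Moreover, $|\omega_{y+1}(A)-\omega_y(A)|\le C_A\delta$, where $C_A$ does not depend on $u$.
\end{lemma}

\begin{proof}
The matrix $A_n$ is supported in $[\min(l,n-1),b+1]$. Put $\Delta_n=A_n-A_{n+1}$. For $l\le n\le b$ we have $\|\Delta_n\|\le C_A\delta$. For $n<l$ the matrix $A_{n+2}$ commutes with $U_n$, so $\Delta_n=U_n\Delta_{n+1}U_n^{-1}-\Delta_{n+1}$. Hence
\begin{equation}\label{eq:decay}
\|\Delta_n\|\le C_A\,\delta^{\,l-n+1},\qquad n\le l.
\end{equation}
It follows that $\sum_n|\omega_y(\Delta_n)|\le C_A\delta\sum_{j\ge0}(K\delta)^j$, with a larger $C_A$. So the last claim of the lemma follows from \eqref{eq:step} with $F=1$.

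To prove \eqref{eq:step}, let $\Gamma(n)$ be the cut whose $k$th vertex lies in the row $y+1$ for $k<n$ and in the row $y$ for $k\ge n$. The cut $\Gamma(n+1)$ is obtained from $\Gamma(n)$ by moving its $n$th vertex across one face, to a vertex $v$. We claim that for every local matrix $A'$,
\begin{equation}\label{eq:flip}
\langle F;A'\rangle_{\Gamma(n+1)}=\langle F;U_nA'U_n^{-1}\rangle_{\Gamma(n)}.
\end{equation}
Let $V'$ be the intersection of $\Gamma(n+1)^+$ with a big box, and $V=V'\cup\{v\}$. Let $\psi'=\psi_{V'}$ and $\psi=\psi_V$ refer to $\Gamma(n+1)$ and $\Gamma(n)$, respectively. Then $\psi=U_n\psi'$. Given the spins outside $V$, the path $\sigma'$ on $\Gamma(n+1)$ has the law $U_n(\sigma,\sigma')\psi'(\sigma')/\psi(\sigma)$. All the numbers $\psi'(\sigma')$ here are positive by Lemma \ref{lem:comb}(b). So the conditional expectation of $(A'\psi')(\sigma')/\psi'(\sigma')$ equals
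$$
\frac{(U_nA'\psi')(\sigma)}{\psi(\sigma)}=\frac{(U_nA'U_n^{-1}\psi)(\sigma)}{\psi(\sigma)},
$$
which proves \eqref{eq:flip}.

Taking the smallest large set $V$, we see that $\langle F;A'\rangle_\Gamma$ is the same for two cuts that coincide on all diagonals within distance $r$ of the support of $A'$. In particular, $\langle F;A\rangle_{y+1}=\langle F;A\rangle_{\Gamma(n)}$ for $n>b+r$. By \eqref{eq:flip} we get $\langle F;A\rangle_{y+1}=\langle F;A_n\rangle_{\Gamma(n)}$ for all $n$. Let $n<l-2r$. Then $A_{n+r+1}$ is supported in $[n+r,b+1]$, and so
\begin{equation}\label{eq:rem}
\langle F;A\rangle_{y+1}=\langle F;A_{n+r+1}\rangle_y+\langle F;A_n-A_{n+r+1}\rangle_{\Gamma(n)}.
\end{equation}

It remains to bound the last term. Let $\xi,\zeta$ be paths on $I=[n-1,b+1]$ with the same end values. There is a path $\zeta'$ that equals $\xi$ for $k\le n+r$ and $\zeta$ for $k\ge n+2r$. (In the restricted case, for $k>n+r$ take the median of $\zeta_k$ and the two numbers $\xi_{n+r}\pm(k-n-r)$.) By Lemma \ref{lem:comb}(b), an assignment with the values $\zeta$ on the cut can be turned into one with the values $\zeta'$ by a change in a fixed region of bounded size. This map is bounded-to-one and changes weights by a bounded factor. Hence
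$$
\langle1;e_{\xi\zeta}\rangle_{\Gamma(n)}\le C(u)\,\langle1;e_{\xi\zeta'}\rangle_{\Gamma(n)}\le C(u)\,\omega_y(e')\le C(u)\,K_0^{|I|},
$$
where $e'$ is the elementary matrix given by the restrictions of $\xi$ and $\zeta'$ to $[n+r,b+1]$. Together with \eqref{eq:decay}, this bounds the last term of \eqref{eq:rem} by $C(u,A,F)(K\delta)^{l-n}$, which tends to zero as $n\to-\infty$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{th:main}
Let $W^u$ be a regular integrable family. Then for every $u$, every $\mu\in\G(W^u)$ is invariant under the translation by $(1,1)$. Moreover, $\mu$ is determined by $\omega_0$.
\end{theorem}

\begin{proof}
Follow the trajectory of $\mu$ towards the regular end. By Lemma \ref{lem:omega} the functionals $\omega_y$ do not change, while $\delta\to0$. So Lemma \ref{lem:step} gives $\omega_{y+1}=\omega_y$ for all $y$. In particular, $\mu$ and its translate by $(1,1)$ have the same $\omega_0$, and it suffices to prove the second claim.

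Consider two trajectories with the same $\omega_0$. They have the same $\omega_y$ for all $y$. Choose a parameter for which $K\delta\le1/2$, and fix $y_0$. We claim that at this parameter $\langle F;A\rangle_y$ is the same for both measures, for all $y\ge y_0$, all local $A$, and all local $F$ that depend only on the rows $y_0,\dots,y-1$.

For $y=y_0$ the function $F$ is constant, and the claim holds. Assume it for some $y$. A local function of the rows $y_0,\dots,y$ is a linear combination of functions $F=F_1\chi$, where $F_1$ depends on the rows $y_0,\dots,y-1$, and $\chi$ is the indicator that the row $y$ equals $\xi$ on some interval. By \eqref{eq:step},
$$
\langle F;A\rangle_{y+1}=\lim_{n\to-\infty}\langle F_1;e_{\xi\xi}A_n\rangle_y,
$$
so the claim holds for $y+1$.

Taking $A=1$, we see that the two measures agree on all local functions. Thus the two trajectories meet, and by Theorem \ref{th:flow} they coincide.
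\end{proof}

\begin{remark}
Every limit of finite volume measures with arbitrary boundary conditions is a Gibbs measure. Hence the theorem has a finite volume form. If $g'$ is the translate of a local function $g$ by $(1,1)$, then $\gamma_{\Lambda_n}(g-g')\to0$ uniformly over all boundary conditions.
\end{remark}

\section{The eight vertex and the restricted height models}

We use the spin form of the eight vertex model \cite[Chapter 10]{Bax}. This is the free case with two spin values, which we denote by $\pm1$. The weight $W(p,p';q,q')$ equals $a$, $b$, $c$, $d$ when $(pq',p'q)$ equals $(+,+)$, $(-,-)$, $(+,-)$, $(-,+)$, respectively. The arrow on an edge of the dual lattice is given by the product of the two spins that it separates. Gibbs measures on arrows correspond bijectively to the Gibbs measures on spins that are invariant under $h\mapsto-h$.

Up to a common factor, any positive weights can be written as
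$$
a=\sqrt\tau\,e^{s/2},\qquad b=\sqrt\tau\,e^{-s/2},\qquad c=e^{t/2},\qquad d=e^{-t/2},
$$
with $\tau>0$ and real $s,t$.

\begin{lemma}\label{lem:8v}
For fixed $\tau$, every solution of
\begin{equation}\label{eq:ode}
\dot s=\sinh t,\qquad\dot t=\tau\sinh s
\end{equation}
gives an integrable family.
\end{lemma}

\begin{proof}
Let $\Pi=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Put $X_{pq}=\frac12(\Pi-\cosh t)$ for $p=q$, and $X_{pq}=\frac\tau2(\Pi-\cosh s)$ for $p\ne q$. The substitution $(m,m',q,q')\mapsto(p'm,pm',pq,p'q')$ reduces \eqref{eq:S} to the case $p=p'=+$. The table lists $M$ and the entrywise quotient $D/M$ in this case, with rows and columns in the order $+,-$.
$$
\begin{array}{c|c|c}
(q,q')&M&D/M\\ \hline
(+,+)&\begin{pmatrix}a^2&cd\\cd&b^2\end{pmatrix}&\begin{pmatrix}0&-\dot t\\ \dot t&0\end{pmatrix}\\[12pt]
(-,-)&\begin{pmatrix}ab&d^2\\c^2&ab\end{pmatrix}&\begin{pmatrix}\dot s&0\\0&-\dot s\end{pmatrix}\\[12pt]
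(+,-)&\begin{pmatrix}ad&bd\\ac&bc\end{pmatrix}&\dfrac12\begin{pmatrix}\dot s+\dot t&\dot s-\dot t\\ \dot t-\dot s&-\dot s-\dot t\end{pmatrix}\\[12pt]
(-,+)&\begin{pmatrix}ac&ad\\bc&bd\end{pmatrix}&\dfrac12\begin{pmatrix}\dot s-\dot t&-\dot s-\dot t\\ \dot s+\dot t&\dot t-\dot s\end{pmatrix}
\end{array}
$$
In the first two lines, \eqref{eq:S} reduces to $cd\,\dot t=\frac12(a^2-b^2)$ and $ab\,\dot s=\frac\tau2(c^2-d^2)$, which is \eqref{eq:ode}. In the third line, the upper left entry of the right-hand side of \eqref{eq:S}, divided by $ad$, is
$$
\tfrac12(e^t-\cosh t)-\tfrac\tau2(e^{-s}-\cosh s)=\tfrac12(\dot s+\dot t).
$$
Passing to the second row replaces $e^t$ by $e^{-t}$, and passing to the second column replaces $e^{-s}$ by $e^s$. In the fourth line the upper left quotient is $\frac\tau2(e^{-s}-\cosh s)-\frac12(e^{-t}-\cosh t)=\frac12(\dot s-\dot t)$. Here the second row has $e^s$ and the second column has $e^t$. All entries agree with the table.
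\end{proof}

\begin{theorem}\label{th:8v}
For all $a,b,c,d>0$, every Gibbs measure on arrow configurations of the eight vertex model is invariant under the translations by $(1,1)$ and $(1,-1)$.
\end{theorem}

\begin{proof}
The reflection $x\mapsto-x$ replaces $(s,t)$ by $(s,-t)$ and exchanges the two diagonal directions. So it suffices to treat $(1,1)$, for all weights. Multiplication of the spins by $(-1)^x$ replaces $(s,t)$ by $(-s,-t)$, and on arrows it commutes with translations. The quantity $\tau\cosh s-\cosh t$ is conserved by \eqref{eq:ode}, and the origin is the only fixed point.

Suppose that this quantity differs from $\tau-1$. Then the orbit of $(s,t)$ is a graph over the whole $s$-axis or the whole $t$-axis. The other coordinate keeps its sign and tends to infinity at both ends. After the second symmetry, if needed, the orbit has an end at which $s,t\to+\infty$. At this end $a^2/c^2=\tau e^{s-t}\to1$, while $b/a\to0$ and $d/c\to0$. Hence the family is regular, and Theorem \ref{th:main} applies.

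Suppose now that $\tau\cosh s-\cosh t=\tau-1$. We show that in this case the Gibbs measure is unique. For $s=t=0$ the weight of a face depends only on the product of its four spins. This is the square plaquette model, in which the sign of the coupling can be changed by flipping the spins on $2\Z\times2\Z$. By \cite{CFMT}, it has a unique Gibbs measure $\mu_*$ at every positive temperature.

Otherwise $s$ and $t$ are both nonzero, and by the two symmetries we may assume that they are positive. The orbit then runs from $(0,0)$ to $(+\infty,+\infty)$, so the family is regular. Along any trajectory $\mu_u\to\mu_*$ as $(s,t)\to(0,0)$, because every limit point is a Gibbs measure for the limiting weights. The number $\omega_0(A)$ is the expectation of a local function that depends continuously on the weights. By Lemma \ref{lem:omega}, every trajectory therefore has the same $\omega_0$ as $\mu_*$. Uniqueness follows from the second claim of Theorem \ref{th:main}.
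\end{proof}

\begin{remark}
For $\tau=1$ and $s>|t|$ the model consists of two independent ferromagnetic Ising models, on the even and on the odd sublattice. The orbit has ends at $(+\infty,\pm\infty)$, so Theorem \ref{th:main} applies to the spins themselves, in both diagonal directions. Applied to the product of an Ising Gibbs measure with itself, it gives a new proof of the translation invariance established in \cite{Aiz}, \cite{Hig}.
\end{remark}

We turn to the restricted case. Let $r\ge3$, $\lambda=\pi/(r+1)$ and $-1<\mathsf p<1$. Put
$$
\theta(u)=\sin u\prod_{n\ge1}\bigl(1-2\mathsf p^n\cos2u+\mathsf p^{2n}\bigr),\qquad\theta_m=\theta(m\lambda).
$$
For $0<|u|<\lambda$, the Andrews--Baxter--Forrester model has the positive weights
\begin{gather*}
W(m,m\pm1;m\mp1,m)=\frac{\theta(\lambda-u)}{\theta(\lambda)},\qquad
W(m\pm1,m;m,m\pm1)=\frac{\theta(m\lambda\pm u)}{\theta_m},\\
W(m\pm1,m;m,m\mp1)=\frac{|\theta(u)|}{\theta(\lambda)}\,\frac{\sqrt{\theta_{m-1}\theta_{m+1}}}{\theta_m}.
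\end{gather*}
Negative $u$ gives the regimes I and II of \cite{ABF}, positive $u$ gives the regimes III and IV, and $\mathsf p=0$ is the critical point.

\begin{theorem}\label{th:abf}
For all these values of $r$, $\mathsf p$ and $u$, every Gibbs measure is invariant under the translation by $(1,1)$. If $u>0$, it is also invariant under the translation by $(1,-1)$.
\end{theorem}

\begin{proof}
By \cite{ABF}, the weights with $\theta(u)$ in place of $|\theta(u)|$ satisfy \eqref{eq:YB} with $R_{pq}(u,v)(m,n)=W^{u-v}(m,p;q,n)$. Since $R(u,u)=1$, they satisfy \eqref{eq:S}. For $u<0$, taking the absolute value multiplies $W(p,p';q,q')$ by $(-1)^{(p-q')/2}$. This preserves \eqref{eq:S} if $X_{pq}(m,n)$ is multiplied by $(-1)^{(m-n)/2}$. Condition \eqref{eq:reg} holds as $u\to0$. So Theorem \ref{th:main} applies on both intervals $(-\lambda,0)$ and $(0,\lambda)$.

For $0<u<\lambda$, inspection of the three types of faces gives
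$$
W^u(p,p';q,q')=\sqrt{\frac{\theta_p\theta_{q'}}{\theta_{p'}\theta_q}}\;W^{\lambda-u}(p',p;q',q).
$$
The factors under the square root cancel around each vertex. Hence the reflection $x\mapsto-x$ maps $\G(W^u)$ onto $\G(W^{\lambda-u})$, and the second claim follows from the first.
\end{proof}

For $u<0$ one should not expect the second invariance, because the ordered phases of regime II described in \cite{ABF} have a longer period in that direction.

\section{Appendix: The origin of the argument}

This section is informal and is not used in the proofs.

Let $T(u)$ be the commuting row-to-row transfer matrices of a regular family, with the regular end at $u=0$. Conjugation by $T(u)$ moves an observable by one row, and conjugation by $T(0)$ moves it by one column. With $\mathcal H(v)=\partial_v\log T(v)$ we have
$$
T(u)\,T(0)^{-1}=\exp\int_0^u\mathcal H(v)\,dv.
$$
Thus the diagonal translation is a composition of infinitesimal symmetries. The operator $L$ at the parameter $v$ realizes the commutator with $\mathcal H(v)$ by local random moves, and Theorem \ref{th:mw} says that this symmetry is unbroken.

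The difficulty is that $\mathcal H(v)$ is realized in this way on the model with parameter $v$, while the given measure has parameter $u$. The operator $B$ carries the measure from one model to the other. It is a Markov version of the boost operator of Tetel'man \cite{Tet}, which generates Baxter's corner transfer matrices, see Thacker \cite{Tha}.

\end{document}
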